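\documentclass[11pt,a4paper]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\ini}{in}

\begin{document}

\noindent{\Large\scshape Minimal growth rates of surface groups and Salem numbers}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\em Abstract.}
We prove that the standard generating set of the fundamental group of a closed hyperbolic surface has the smallest balls, of every radius, among all finite generating sets. The minimal growth rate of such a group is therefore the growth rate of a planar Coxeter group, and in the orientable case it is Cannon's Salem number. This solves a problem of Grigorchuk and de la Harpe. We also show that a generating set of minimal size either comes from a gluing of a polygon, or has growth rate bounded below by a strictly larger Pisot number.

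\section{Introduction}\label{sec:intro}

The fundamental group $G$ of a closed surface $\Sigma$ of Euler characteristic $2-n<0$ has one of the presentations
\begin{equation}\label{eq:standard}
\langle x_1,\dots,x_n \mid [x_1,x_2]\cdots[x_{n-1},x_n]\rangle,
\qquad
\langle x_1,\dots,x_n \mid x_1^2\cdots x_n^2\rangle ,
\end{equation}
according to whether $\Sigma$ is orientable or not. Here $n\geq 3$ is the rank of $G$, and $n=2g$ for the orientable surface of genus $g$. The set $S=\{x_1,\dots,x_n\}$ is the \emph{standard generating set}.

For a finite generating set $T$ of $G$, let $v_k(T)$ be the number of elements that are products of at most $k$ elements of $T\cup T^{-1}$. The \emph{growth rate} of $G$ with respect to $T$, and the \emph{minimal growth rate} of $G$, are
\[
\omega(G,T)=\lim_{k\to\infty}\sqrt[k]{v_k(T)},\qquad \omega(G)=\inf_T\,\omega(G,T).
\]

We call $T$ \emph{geometric} if $|T|=n$ and $G=\langle T\mid r\rangle$ for a word $r$ in which every generator occurs exactly twice, counting its inverse. Gluing the sides of a $2n$--gon according to $r$ then gives a closed surface. It has a single vertex, because $G$ is neither free nor a free product. Hence the Cayley graph $\Cay(G,T)$ is the $1$--skeleton of the tiling of $\mathbb H^2$ by regular $2n$--gons with angles $\pi/n$. This tiling is self-dual, so the same graph is the Cayley graph of the Coxeter group
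\[
P_n=\langle s_1,\dots,s_{2n}\mid s_i^2,\ (s_is_{i+1})^n,\ \ i\in\Z/2n\rangle .
\]
All geometric generating sets, including $S$, thus have the same ball sizes $a_k=v_k(S)$. Steinberg's formula \cite{St} for $P_n$ gives
\begin{equation}\label{eq:series}
\sum_{k\geq0}a_kz^k=\frac{1}{1-z}\cdot\frac{(1+z)(1+z+\dots+z^{n-1})}{1-(2n-2)(z+\dots+z^{n-1})+z^n}.
\end{equation}
In particular, $\omega(G,S)$ is the largest real root $\tau_n$ of
\[
z^n-(2n-2)(z^{n-1}+\dots+z)+1 .
\]

A real algebraic integer greater than $1$ is a \emph{Pisot number} if its other conjugates lie in the open unit disc. It is a \emph{Salem number} if they lie in the closed unit disc and one of them lies on the circle. Both are Perron numbers. By Cannon--Wagreich \cite{CW} and Parry \cite{Pa}, $\tau_n$ is a Salem number, except that $\tau_3=(5+\sqrt{21})/2$ is a quadratic unit. The arithmetic study of growth rates of Coxeter groups grew out of this example. It includes the conjecture of Kellerhals and Perren \cite{KP}, and the theorem of Kolpakov and Talambutsa \cite{KT} that $\infty$--spanned Coxeter groups, such as $P_n$, have Perron growth rates.

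These results concern a fixed generating set. Whether $\tau_n$ is an invariant of the group itself, namely whether $\omega(G)=\tau_n$, is a long-standing problem, see Grigorchuk and de la Harpe \cite{GH} and \cite[Chapter VII]{H}. The minimal growth rate is known for free groups \cite{Gro}, and for several groups acting on trees, such as $\mathrm{PGL}_2(\Z)$ and the groups $BS(1,p)$ with $p$ prime \cite{BT1,BT2}. For orientable surfaces the classical bound is $\omega(G)\geq 4g-3$. Fujiwara and Sela \cite{FS} proved that the infimum $\omega(G)$ is attained. Recently Fujiwara, Kim and Tanaka \cite{FKT} obtained a new lower bound and showed that the minimum is attained on a generating set of minimal size, leaving its value open. Our main result determines this value, and in fact compares the entire growth functions.

\begin{theorem}\label{thm:main}
Let $G$ be the fundamental group of a closed surface of Euler characteristic $2-n<0$. Then $v_k(T)\geq v_k(S)$ for every finite generating set $T$ of $G$ and every $k\geq 0$. In particular, $\omega(G)=\tau_n$.
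\end{theorem}

Steinberg's formula and finite automata handle one generating set at a time. The relator of $G$ in an $n$--element generating set can be arbitrarily long and need not satisfy any small cancellation condition, so these tools do not give uniform estimates.

We count cycles instead. The cycles of $\Cay(G,T)$ form a free module of rank one over the group algebra $\C G$, generated by the vector of Fox derivatives of the relator. The key step is an inequality in $\C G$: if the support of $b$ is not contained in a coset of a cyclic subgroup, then the products $vb$, with $v$ in a subspace $V$, together involve at least $2\dim V$ group elements. Its proof uses Newton polygons, the logarithmic Gauss map of a plane curve \cite{Ka}, and Cohn's division algorithm for non-commutative power series \cite{Co}. It follows that the finite subgraphs of a non-geometric Cayley graph have few independent cycles, and this forces its balls to be large.

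The same argument separates the geometric generating sets from all others of minimal size. Let $\beta_n$ be the positive root of
\[
z^{n-1}-(2n-2)(z^{n-2}+\dots+z+1),
\]
which is a Pisot number by \cite{Br}.

\begin{theorem}\label{thm:gap}
Let $T$ be a generating set of $G$ with $n$ elements that is not geometric. Then $v_k(T)>v_k(S)$ for all $k\geq n$, and $\omega(G,T)\geq\beta_n>\tau_n$.
\end{theorem}

For example, in genus $2$ we have $\tau_4\approx 6.9798$ and $\beta_4\approx 6.9824$.

In Section~\ref{sec:construct} we describe the cycle space of a Cayley graph of $G$, and Section~\ref{sec:lemmas} contains the estimates on it. Theorems~\ref{thm:main} and~\ref{thm:gap} are proved in Section~\ref{sec:proofs}. Section~\ref{sec:geom} gives applications and returns to Coxeter groups.

\section{Cycle spaces and their properties}

\subsection{Constructing the cycle space}\label{sec:construct}

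We shall use the following known properties of $G$.
\begin{itemize}
\item[(G1)] A subgroup of infinite index is free. A subgroup of finite index $i$ is a closed surface group of rank $2+i(n-2)$. The space $H_1(G;\F_2)$ has dimension $n$.
\item[(G2)] The group $G$ is torsion-free, and every non-trivial element has cyclic centraliser.
\item[(G3)] The algebra $\C G$ has no zero divisors, since $G$ is locally indicable \cite{Hi}.
\item[(G4)] Every generating $n$--tuple of $G$ is Nielsen equivalent to the standard one. This is due to Zieschang \cite{Zi}, and in full generality to Louder \cite{Lo}.
\end{itemize}

In the rest of this section $T$ is a generating set with $n$ elements. Its image in $H_1(G;\F_2)$ is a basis. By (G4) we have $G=\langle T\mid r\rangle$, where $r$ is the image of the relator in \eqref{eq:standard} under an isomorphism of free groups. We take $r$ cyclically reduced. The presentation complex $X$ is homotopy equivalent to $\Sigma$. Its universal cover is therefore contractible, and has $\Cay(G,T)$ as its $1$--skeleton.

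For $x\in T$, let $e_x$ be the edge from $1$ to $x$. Let $\rho$ be the closed path that starts at $1$ and reads $r$. By Weinbaum's theorem \cite{We}, no proper non-empty subword of $r$ is trivial in $G$, so $\rho$ is a simple cycle. As a $1$--chain it has the form
\[
\rho=\sum_{x\in T}b_x\,e_x,\qquad b_x\in\Z G,
\]
where $b_x$ is the image of the Fox derivative $\partial r/\partial x$. The support $\supp b_x$ consists of the $\gamma\in G$ for which $\rho$ traverses $\gamma e_x$ in either direction. Its size is the number of occurrences of $x^{\pm1}$ in $r$, and all non-zero coefficients are $\pm1$.

For a subspace $V\subset\C G$, let $\supp V$ be the union of the supports of its elements. For a finite subgraph $K\subset\Cay(G,T)$, let $e(K)$ be its number of edges and let $c(K)=\dim H_1(K;\C)$. Every $1$--cycle of $\Cay(G,T)$ equals $a\rho$ for a unique $a\in\C G$. So the space $V_K$ of those $a$ for which $a\rho$ is carried by $K$ satisfies
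\begin{equation}\label{eq:edges}
\dim V_K=c(K),\qquad e(K)\geq\sum_{x\in T}|\supp(V_K\,b_x)| .
\end{equation}

We call a non-zero element $b\in\C G$ \emph{thin} if $\supp b\subset\langle h\rangle d$ for some $h,d\in G$, and \emph{thick} otherwise. Whenever $b_x$ is thin, we fix such an element $h$ and denote it by $h_x$.

\subsection{Auxiliary lemmas}\label{sec:lemmas}

\begin{lemma}[Free subgroup lemma]\label{lem:free}
Let $h_1,\dots,h_j\in G$ have linearly independent classes in $H_1(G;\F_2)$. Then either they freely generate a free group, or $j=n$ and they generate $G$.
\end{lemma}
\begin{proof}
The subgroup that they generate has rank exactly $j$. If it is free, they form a basis. Otherwise it has finite index $i$ by (G1), and $2+i(n-2)=j\leq n$ forces $i=1$ and $j=n$.
\end{proof}

\begin{lemma}[Homology lemma]\label{lem:homology}
Each $x\in T$ occurs in $r$ a positive even number of times. The elements $h_x$, for those $x$ with $b_x$ thin, have linearly independent classes in $H_1(G;\F_2)$.
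\end{lemma}
\begin{proof}
All exponent sums in $r$ are even, because $\dim H_1(G;\F_2)=n$. Hence each $b_x$, reduced modulo $2$, lies in the augmentation ideal $I$ of $\F_2G$. The cellular cochain complex of $X$ and Poincar\'e duality give
\[
\F_2G\Big/\sum_{x\in T}b_x\,\F_2G\;=\;H^2(\Sigma;\F_2G)\;=\;\F_2 .
\]
Thus the $b_x$ generate $I$ as a right ideal. Their $n$ classes span $I/I^2=H_1(G;\F_2)$, and so form a basis. In particular $b_x\neq0$.

The class of $b_x$ is the sum of the classes of the elements of $\supp b_x$. If this support lies in $\langle h_x\rangle d$, then, since it has even size, the sum is a multiple of the class of $h_x$. Being non-zero, it equals that class.
\end{proof}

\begin{lemma}[Polygon lemma]\label{lem:polygon}
If $b_x$ is thin for every $x\in T$, then $T$ is geometric.
\end{lemma}
\begin{proof}
Fix $x\in T$, and let $s$ be the number of occurrences of $x^{\pm1}$ in $r$. We have to show that $s\leq2$. Project $\rho$ to the Schreier graph $\langle h_x\rangle\backslash\Cay(G,T)$. All the $x$--edges of $\rho$ project to a single edge $\varepsilon$.

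The other edges of $\rho$ have pairwise distinct images. Indeed, suppose that distinct $d,d'\in\supp b_y$, with $y\neq x$, give the same image. Then $d'd^{-1}$ is a non-trivial element of $\langle h_x\rangle\cap\langle h_y\rangle$. By (G2), $h_x$ and $h_y$ lie in one cyclic group, contrary to the Homology lemma.

Let $Z$ be the graph formed by the images of these other edges and by the $\nu\in\{1,2\}$ endpoints of $\varepsilon$. By the Free subgroup lemma, $T\setminus\{x\}$ freely generates a subgroup of $G$. So the fundamental group of each component of $Z$ embeds in a conjugate of $\langle h_x\rangle$, and $\chi(Z)\geq0$.

Let $s'$ be the number of maximal non-empty subwords of the cyclic word $r$ that avoid $x^{\pm1}$. These give $s'$ edge-disjoint paths that cover the edges of $Z$ and have their ends at endpoints of $\varepsilon$. A path with $l$ edges brings at most $l-1$ further vertices. Thus $0\leq\chi(Z)\leq\nu-s'$.

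If no two letters $x^{\pm1}$ are cyclically adjacent in $r$, then $s=s'\leq2$. Otherwise $\varepsilon$ is a loop, so $s'\leq1$. After a cyclic permutation and possibly an inversion, $r=x^su$ with $u$ a word in $T\setminus\{x\}$. For this relator,
\[
b_x=1+x+\dots+x^{s-1},\qquad b_y=x^s\,\partial u/\partial y\quad(y\neq x).
\]
A character $\xi\colon G\to\C^*$ annihilates all these elements if and only if $H_2(\Sigma;\xi)\neq0$. By Poincar\'e duality this happens exactly when $\xi$ is the orientation character $\theta$. Since $s$ is even, $\theta(x^s)=\theta(u)=1$. For every $\zeta\neq1$ with $\zeta^s=1$, the assignment $x\mapsto\zeta$, $y\mapsto\theta(y)$ therefore defines a character that annihilates $b_x$ and all the $b_y$. Hence there is only one such $\zeta$, and $s=2$.
\end{proof}

So a non-geometric generating set has at least one thick derivative. The next three lemmas show that multiplication by a thick element at least doubles supports.

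For $\lambda=(\lambda_1,\lambda_2)\in\C^2$, let $D_\lambda$ be the derivation of $\C[\Z^2]=\C[x^{\pm1},y^{\pm1}]$ given by
\[
D_\lambda(x^iy^j)=(\lambda_1i+\lambda_2j)\,x^iy^j .
\]
The \emph{Newton polygon} of a Laurent polynomial is the convex hull of its exponents. The Newton polygon of a product is the Minkowski sum of those of the factors.

\begin{lemma}[Tangent lemma]\label{lem:tangent}
Let $p\in\C[\Z^2]$ have a two-dimensional Newton polygon. Then for some $\lambda$ we can write $p=\delta p_0$ and $D_\lambda p=\delta p_1$, where $p_0$ and $p_1$ are coprime and have a common zero in $(\C^*)^2$.
\end{lemma}
\begin{proof}
Write $p=\mu\prod_i f_i^{m_i}$, where $\mu$ is a unit and the $f_i$ are pairwise non-associate irreducible elements. Put $\delta=\mu\prod_i f_i^{m_i-1}$ and $p_0=\prod_i f_i$. Then $D_\lambda p=\delta p_1$, where
\[
p_1=\frac{D_\lambda\mu}{\mu}\,p_0+\sum_i m_i\,(D_\lambda f_i)\prod_{j\neq i}f_j .
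\]
The Newton polygon of $D_\lambda f_i$ is contained in that of $f_i$. So $f_i$ divides $D_\lambda f_i$ only if the quotient is a constant, that is, only if $\lambda$ is constant on the exponents of $f_i$. For $\lambda$ outside finitely many lines in $\C^2$ this happens for no $i$, and then $p_0$ and $p_1$ are coprime.

If two of the curves $f_i=0$ meet, their intersection point is a common zero of $p_0$ and $p_1$. Suppose that all the $f_i$ have one-dimensional Newton polygons. Then each is a unit times $x^ay^b-\alpha$ with $\alpha\neq0$. Two of the vectors $(a,b)$ are not parallel, and the corresponding curves meet.

It remains to consider the case where some $f=f_i$ has a two-dimensional Newton polygon. Then $f$ divides no $D_\lambda f$ with $\lambda\neq0$. So $yf_y/xf_x$ is a well-defined non-constant rational function on the irreducible curve $f=0$, and it takes all but finitely many values. Hence, for $\lambda$ outside finitely many lines, $D_\lambda f=\lambda_1xf_x+\lambda_2yf_y$ vanishes at some point of this curve. That point is a common zero of $p_0$ and $p_1$.
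\end{proof}

For the next lemma, let $\Lambda$ be either the free group $\langle x,y\rangle$ or the group $\langle x,y,z\mid x^2y^2z^2\rangle$. Let $\pi\colon\Lambda\to\Z^2$ send $x,y$ to the standard basis. The formula $D_\lambda\gamma=\lambda(\pi\gamma)\,\gamma$ defines a derivation of $\C\Lambda$. It lifts the derivation above and does not enlarge supports.

We use the Magnus map from $\Lambda$ to the ring $\mathcal P$ of complex power series in two non-commuting variables $A,B$. It is given by $x\mapsto e^A$, $y\mapsto e^B$ and, in the second case, $z\mapsto(e^{2A}e^{2B})^{-1/2}$. This map is injective. For the free group this is Magnus's theorem. The second group is needed only when $n=3$. It is obtained from a free group by adjoining a root of an element that is not a proper power, and injectivity is due to Baumslag \cite{Ba}; it also follows from \cite{JZ}. The images are group-like series, and distinct group-like series are linearly independent. Thus $\C\Lambda$ embeds in $\mathcal P$.

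\begin{lemma}[Independence lemma]\label{lem:independence}
Let $b\in\C\Lambda$ be such that $\pi(b)$ has a two-dimensional Newton polygon. Then there is $\lambda$ such that $ub=v\,D_\lambda b$, with $u,v\in\C\Lambda$, implies $v=0$.
\end{lemma}
\begin{proof}
Apply the Tangent lemma to $p=\pi(b)$, and put $b'=D_\lambda b$. Both $b$ and $b'$ are non-zero. The common zero of $p_0$ and $p_1$ is a character $\xi$ of $\Z^2$. After applying the automorphism $\gamma\mapsto\xi(\pi\gamma)\gamma$ of $\C\Lambda$, we may assume that it is the point $(1,1)$.

Suppose that $ub=vb'$ with $v\neq0$, so that also $u\neq 0$. We claim that one of $b,b'$ is a left multiple of the other in $\mathcal P$. The argument is Cohn's \cite{Co}, and is symmetric in $b$ and $b'$. Assume that the order of $b$ is at most that of $b'$. The lowest homogeneous parts satisfy $u_0b_0=v_0b'_0$, with $\deg v_0\leq\deg u_0$. Choose a monomial that occurs in $v_0$, and compare the terms on both sides that begin with it. This gives $b_0'=qb_0$ for a homogeneous polynomial $q$. Now $b'-qb$ has larger order than $b'$, and $(u-vq)b=v(b'-qb)$. We repeat this step and pass to the limit, obtaining $b'\in\mathcal Pb$.

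Let the variables commute. The resulting ring $\C[[A,B]]$ is the completion of $\C[\Z^2]$ at $(1,1)$. In it, one of $\delta p_0$, $\delta p_1$ divides the other, so the ideal $(p_0,p_1)$ is principal. But this ideal is proper, since $p_0$ and $p_1$ vanish at $(1,1)$, and it has finite codimension, since they are coprime. No principal ideal of $\C[[A,B]]$ has both properties.
\end{proof}

\begin{lemma}[Doubling lemma]\label{lem:doubling}
Let $b\in\C G$ be thick, and let $V\subset\C G$ be a finite-dimensional subspace. Then $|\supp(Vb)|\geq2\dim V$.
\end{lemma}
\begin{proof}
We use induction on $|\supp b|$. Multiplying $b$ on the right by a group element, we may assume that $1\in\supp b$. The subgroup $\Lambda$ generated by $\supp b$ is then not cyclic.

Let $V_\gamma$ be the projection of $V$ to the span of the coset $\gamma\Lambda$. The set $\supp(Vb)$ is the disjoint union of the sets $\supp(V_\gamma b)$, and $\dim V\leq\sum\dim V_\gamma$, where one $\gamma$ is taken from each coset. So we may assume that $V\subset\C\Lambda$.

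By (G1), the space $H_1(\Lambda;\R)$ has dimension $m\geq2$. The convex hull $\Pi$ of the image of $\supp b$ in this space has dimension $m$, because $\supp b$ contains $1$ and generates $\Lambda$.

A facet of $\Pi$ is the set where some homomorphism $\phi\colon\Lambda\to\R$ attains its maximum on $\Pi$. For $0\neq v\in\C\Lambda$, let $\ini(v)$ be the sum of the terms of $v$ on which $\phi$ is largest. The span $\ini(V)$ of the elements $\ini(v)$, $v\in V$, has the same dimension as $V$. By (G3) we have $\ini(vb)=\ini(v)\ini(b)$, and hence
\[
\supp\bigl(\ini(V)\ini(b)\bigr)\subset\supp(Vb).
\]
Since $\ini(b)$ has smaller support than $b$, we are done by induction if $\ini(b)$ is thick for some facet.

Suppose that $\ini(b)$ is thin for every facet. Then all facets are segments, so $m=2$. By (G1), $\Lambda$ is one of the two groups in the Independence lemma. The elements of $\supp b$ over an edge of $\Pi$ lie in a coset $\langle h\rangle d$, and $\pi(h)\neq0$ because the edge has two distinct ends. So exactly one element of $\supp b$ lies over each vertex of $\Pi$. It follows that the Newton polygon of $\pi(b)$ is $\Pi$.

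Take $\lambda$ from the Independence lemma. If $D_\lambda(vb)=v'b$ with $v,v'\in V$, then $v\,D_\lambda b=(v'-D_\lambda v)\,b$, and so $v=0$. Hence $Vb+D_\lambda(Vb)$ has dimension $2\dim V$. All its elements are supported in $\supp(Vb)$.
\end{proof}

A single thin element need not double supports, but several independent ones almost do so on average.

\begin{lemma}[Forest lemma]\label{lem:forest}
Let $h_1,\dots,h_j\in G$, $j\geq1$, freely generate a free group. Let $b_i\in\C G$ have support of size at least $2$ contained in a coset $\langle h_i\rangle d_i$. Then every non-zero finite-dimensional subspace $V\subset\C G$ satisfies
\[
\sum_{i=1}^j|\supp(Vb_i)|\geq(2j-1)\dim V+1 .
\]
\end{lemma}
\begin{proof}
We may assume that $d_i=1$. Put $Y=\supp V$, and let $\nu_i$ be the number of cosets $\gamma\langle h_i\rangle$ that meet $Y$. The projection $V_\gamma$ of $V$ to the span of such a coset is non-zero. The space $V_\gamma b_i$ contains no group element, because $b_i$ is not a unit of $\C[h_i^{\pm1}]$. Hence $|\supp(V_\gamma b_i)|\geq\dim V_\gamma+1$. Summing over the cosets gives
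\[
|\supp(Vb_i)|\geq\dim V+\nu_i .
\]

Form the bipartite graph in which each $\gamma\in Y$ is joined to the $j$ cosets $\gamma\langle h_i\rangle$. A cycle in it would give a non-trivial relation between the $h_i$, so it is a forest. It has $j|Y|$ edges and $|Y|+\sum\nu_i$ vertices. Therefore
\[
\sum_i\nu_i\geq(j-1)|Y|+1\geq(j-1)\dim V+1,
\]
and the lemma follows.
\end{proof}

\begin{lemma}[Sparsity lemma]\label{lem:sparse}
Suppose that $T$ is not geometric. Then every finite subgraph $K\subset\Cay(G,T)$ with $c(K)\geq1$ satisfies $e(K)\geq(2n-1)\,c(K)+1$.
\end{lemma}
\begin{proof}
Put $c=c(K)$, and let $j$ be the number of $x\in T$ with $b_x$ thin. By the Polygon lemma, $j\leq n-1$. By the Homology lemma and the Free subgroup lemma, the corresponding elements $h_x$ freely generate a free group. If $j\geq1$, then \eqref{eq:edges}, the Doubling lemma and the Forest lemma give
\[
e(K)\geq2(n-j)c+(2j-1)c+1=(2n-1)c+1 .
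\]
If $j=0$, the Doubling lemma gives $e(K)\geq2nc\geq(2n-1)c+1$.
\end{proof}

We now apply this to the part of a ball that carries its cycles.

\begin{lemma}[Ball lemma]\label{lem:ball}
Suppose that $T$ is not geometric, and write $v_k=v_k(T)$. For $k<n$, the number $v_k$ is the size of the ball of radius $k$ in the $2n$--regular tree. For $k\geq n$,
\begin{equation}\label{eq:ball}
v_k\geq(2n-2)(v_{k-1}+\dots+v_{k-n+1})+2n .
\end{equation}
\end{lemma}
\begin{proof}
The graph $\Cay(G,T)$ is $2n$--regular. It is bipartite, since $r$ has even length. Define the \emph{level} of a vertex as its distance from $1$, so that every edge joins consecutive levels. Call a vertex a \emph{peak} if at least two edges lead down from it.

A peak on level $k$ gives a simple cycle of length at most $2k$. By the Sparsity lemma, simple cycles have length at least $2n$. So there are no peaks on levels $k<n$, which proves the first claim.

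Let $B_j$ be the subgraph spanned by the levels $0,\dots,j$, and put $c_j=c(B_j)$. Counting the ends of edges at the vertices of $B_{j-1}$ gives $e(B_j)+e(B_{j-1})=2n\,v_{j-1}$. Since $e(B_j)=v_j-1+c_j$, we obtain
\begin{equation}\label{eq:degree}
c_j+c_{j-1}=(2n-1)v_{j-1}+2-v_j\qquad(j\geq1).
\end{equation}
We claim that for $k\geq n$,
\begin{equation}\label{eq:claim}
\sum_{j=k-n+2}^{k}(c_j+c_{j-1})\leq v_{k-n+1}-2 .
\end{equation}
Substituting \eqref{eq:degree} in \eqref{eq:claim} gives exactly \eqref{eq:ball}.

If $c_k=0$, the left side of \eqref{eq:claim} vanishes and the claim is clear. Otherwise, let $K$ be the union of all geodesics from $1$ to the peaks in $B_k$. This graph is connected, and it contains every edge leading down from any of its vertices.

Let $N_j$ be the number of vertices of $K$ on level $j$. The number $d_j=c_j-c_{j-1}$ is the sum, over the vertices on level $j$, of the number of downward edges minus one. So there are at most $d_j$ peaks on level $j$. For $1\leq j\leq k$, the graph $K$ has exactly $N_j+d_j$ edges between levels $j-1$ and $j$. In particular, $c(K)=c_k$.

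Every vertex of $K$ is a peak or has an upward edge in $K$. Hence
\[
N_k\leq d_k,\qquad N_{j-1}\leq N_j+d_j+d_{j-1}\quad(2\leq j\leq k).
\]
By downward induction, $N_j\leq2c_k-c_j-c_{j-1}$ for $1\leq j\leq k$. We use this estimate on the top $n-1$ levels, and bound the remaining levels by the whole ball. It shows that $K$ has at most
\[
v_{k-n+1}+(2n-2)c_k-\sum_{j=k-n+2}^{k}(c_j+c_{j-1})
\]
vertices. On the other hand, $K$ has $e(K)-c_k+1\geq(2n-2)c_k+2$ vertices, by the Sparsity lemma. This proves \eqref{eq:claim}.
\end{proof}

\section{Proofs of main theorems}\label{sec:proofs}

Both theorems follow by comparing the Ball lemma with the recursion for the standard ball sizes. Multiply \eqref{eq:series} by $1-(2n-2)(z+\dots+z^{n-1})+z^n$ and compare the coefficients of $z^k$. This gives
\begin{equation}\label{eq:recursion}
a_k=(2n-2)(a_{k-1}+\dots+a_{k-n+1})-a_{k-n}+2n\qquad(k\geq n).
\end{equation}
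Also, for every $k$, the number $a_k$ is at most the size of the ball of radius $k$ in the $2n$--regular tree.

\paragraph{Proof of Theorem~\ref{thm:main}.}
Choose a subset $T_0\subset T$ of $n$ elements whose classes form a basis of $H_1(G;\F_2)$. By the Free subgroup lemma, $T_0$ either freely generates a free group or generates $G$. In the first case $v_k(T)$ is at least the size of the ball in the $2n$--regular tree, and hence at least $a_k$.

In the second case $v_k(T)\geq v_k(T_0)$. If $T_0$ is geometric, then $v_k(T_0)=a_k$. If not, the Ball lemma gives $v_k(T_0)\geq a_k$ for $k<n$. For $k\geq n$, subtracting \eqref{eq:recursion} from \eqref{eq:ball} gives
\begin{equation}\label{eq:difference}
v_k(T_0)-a_k\geq(2n-2)\sum_{i=1}^{n-1}\bigl(v_{k-i}(T_0)-a_{k-i}\bigr)+a_{k-n}.
\end{equation}
By induction, $v_k(T_0)\geq a_k$ for all $k$. Taking $k$--th roots, we get $\omega(G,T)\geq\tau_n=\omega(G,S)$. \qed

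\paragraph{Proof of Theorem~\ref{thm:gap}.}
Inequality \eqref{eq:difference} applies with $T_0=T$. Its right side is positive, so $v_k(T)>a_k$ for $k\geq n$.

Choose $\kappa>0$ such that $v_k(T)\geq\kappa\beta_n^k$ for $k<n$. By \eqref{eq:ball} and the equation defining $\beta_n$, the same inequality holds for all $k$. Thus $\omega(G,T)\geq\beta_n$.

Finally, let $Q(z)$ be the polynomial defining $\beta_n$. It has one positive root and is positive to the right of it. The polynomial defining $\tau_n$ is $zQ(z)+1$. So $Q(\tau_n)=-1/\tau_n<0$, and $\tau_n<\beta_n$. \qed

\begin{remark}
The Sparsity lemma fails for geometric generating sets: the $2n$ polygons around a vertex form a graph with $c=2n$ and $e=(2n-1)c$. Such configurations account for the term $-a_{k-n}$ in \eqref{eq:recursion}, and so for the difference between the Salem number $\tau_n$ and the Pisot number $\beta_n$. We do not claim that $\beta_n$ is the second smallest growth rate of $G$. Nor does our estimate decide whether $S$ also minimises the geodesic growth rate, the other quantity studied in \cite{KT}.
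\end{remark}

\section{Geometric applications}\label{sec:geom}

Theorem~\ref{thm:gap} identifies the minimising generating sets of size $n$ with the geometric ones. By Magnus's conjugacy theorem \cite[Chapter II]{LS}, such a set determines its relator up to cyclic permutation and inversion. Up to automorphisms of $G$ and inversions of generators, these sets therefore correspond bijectively to the combinatorial types of cell decompositions of $\Sigma$ with one vertex and one face.

Growth rates do not increase under epimorphisms. So $\tau_n$ is a lower bound for the minimal growth rate of every finitely generated group that maps onto $G$. For a family of closed $3$--manifolds this bound is the exact value.

\begin{theorem}\label{thm:bundles}
Let $M$ be a principal circle bundle over a closed surface of Euler characteristic $2-n<0$. Then $\omega(\pi_1M)=\tau_n$.
\end{theorem}
\begin{proof}
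The group $\pi_1M$ is a central extension of $G$ by an infinite cyclic group $\langle t\rangle$. Theorem~\ref{thm:main} gives $\omega(\pi_1M)\geq\tau_n$. Generate $\pi_1M$ by $t$ and lifts of the elements of $S$. By the linear isoperimetric inequality in $G$, there is a constant $C$ such that any word of length at most $2k$ that is trivial in $G$ represents $t^j$ with $|j|\leq Ck$. Hence the ball of radius $k$ has at most $(2Ck+1)a_k$ elements.
\end{proof}

The same question can be asked for the growth rates of Coxeter groups considered in \cite{KT}. Some restriction is needed there, since Bossart and Bucher \cite{BB} exhibit groups with two Coxeter generating sets of different growth rates. For one class the answer follows quickly from Grigorchuk's comparison of a group with its graded algebra \cite{Gri}. We record it, although it may be known.

\begin{theorem}\label{thm:coxeter}
Let $(W,S_W)$ be a Coxeter system of finite rank in which every finite exponent $m_{st}$ is a power of $2$. Then $v_k(T)\geq v_k(S_W)$ for every finite generating set $T$ of $W$ and every $k\geq 0$.
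\end{theorem}
\begin{proof}
In $\F_2W$ put $u_s=1+s$, so that the relation $s^2=1$ becomes $u_s^2=0$. Modulo these relations, for $j$ a power of $2$,
\[
(u_su_t)^j+(u_tu_s)^j=(u_su_t+u_tu_s)^j=(st+ts)^j=(st)^j+(ts)^j .
\]
Taking $2j=m_{st}$, we see that the Coxeter relations become the braid relations for the $u_s$. So $\F_2W$ is the nil-Coxeter algebra of $W$, which has a basis indexed by $W$ and graded by length. Its augmentation ideal $I$ thus satisfies $\dim\F_2W/I^{k+1}=v_k(S_W)$. This quotient is spanned by the products of at most $k$ elements of $T$.
\end{proof}

For an $\infty$--spanned Coxeter group in this class, the Perron number $\omega(W,S_W)$ of \cite{KT} is therefore an invariant of the abstract group. In particular, $\omega(P_n)=\tau_n=\omega(G)$ whenever $n\geq4$ is a power of $2$. For $G$ itself the graded algebra has only $n$ generators, so this argument cannot give a bound above $n$, whereas $\tau_n$ is close to $2n-1$.

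\end{document}
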